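\documentclass[11pt,a4paper,reqno]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathbb S}\newcommand{\im}{\mathrm i}
\newcommand{\cH}{\mathcal H}\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}\newcommand{\cS}{\mathcal S}
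\newcommand{\e}{\varepsilon}\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Op}{Op^w}\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Stability versus growth of Sobolev norms for completely resonant\\
quantum harmonic oscillators on $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the harmonic oscillator on $\R^2$ driven by a selfadjoint, $2\pi$-periodic pseudodifferential operator of order zero. Langella, Maspero and Rotolo proved that for a generic perturbation some solution has Sobolev norms growing at the maximal rate $t^s$. We determine which solutions do so. We prove that Diophantine tori of the averaged symbol block the energy cascade for all times: for almost every choice of lower order terms they produce dense point spectrum and an invariant subspace of positive density on which smooth solutions have bounded Sobolev norms. For an explicit open class of principal symbols we obtain a complete dichotomy: each solution is either almost periodic or grows exactly like $t^s$. Finally we exhibit open sets of perturbations in which, for a Baire generic element, every nonzero solution grows like $t^s$, while for almost every element the stable subspace has density as close to one as we wish.
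\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the long time behaviour of the solutions of
\begin{equation}\label{eq}
\im\partial_t u=H_0u+V(t,x,D)u,\qquad H_0:=\tfrac12(-\Delta+|x|^2),\qquad x\in\R^2,
\end{equation}
where $V$ is a selfadjoint pseudodifferential operator of order zero, $2\pi$-periodic in time. The forcing resonates with all the spectral gaps of $H_0$. We measure the transfer of energy to high modes with the norms $\|u\|_s:=\|H_0^su\|_{L^2}$ of the Sobolev spaces $\cH^s$.

These norms cannot grow faster than $t^s$ \cite{Delort,MR}. Langella, Maspero and Rotolo \cite{LMR} proved that, for an open and dense set of perturbations, \emph{some} solution attains this rate. Their solutions come from a small interval of quasi-energies on which a Mourre estimate holds. This leaves open the fate of the other solutions, and in particular whether the cascade is the rule or the exception. We show that the answer depends on the meaning of ``typical''. In rough terms:

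\begin{theorem}\label{rough}
For every $\e>0$ there is a non-empty open set $\cO$ of perturbations with the following properties.
\begin{itemize}
\item[(a)] For a Baire generic $V\in\cO$ and all $s>0$, every nonzero solution in $\cH^s$ satisfies $\|u(t)\|_s\asymp t^s$ as $t\to+\infty$.
\item[(b)] For almost every $V\in\cO$, each solution in $\cH^s$ is either almost periodic in $L^2$ or satisfies $\|u(t)\|_s\asymp t^s$. Moreover there is a closed invariant subspace, containing a proportion at least $1-\e$ of the high energy states, on which all smooth solutions have bounded Sobolev norms.
\end{itemize}
\end{theorem}

Precise versions are Theorems \ref{main} and \ref{open} below. The first of them applies to every perturbation, with no smallness assumption.

Let us describe the mechanism. The resonant average of the principal symbol is a function $h$ on the contact sphere $\Sp^3$, and each level of $h$ carries a characteristic foliation. If this foliation is Morse--Smale there is an escape function, and the energy cascades. Such levels are generically dense, but they need not have full measure: when the levels are tori, a set of positive measure of them may carry a linear Diophantine foliation. We prove that at such an energy one can cut a generalized eigenfunction at any frequency $N$ with an error $O(N^{-\infty})$. Energy can then pass between distant frequencies only through very precise resonances, and these are absent for almost every choice of the lower order terms. For a Baire generic choice the opposite happens: the eigenvalues are pushed into the Morse--Smale intervals, where they dissolve.

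\medskip
\noindent{\bf Related literature.}
The first order zero perturbation of the oscillator with solutions growing like $t^s$ is due to Delort \cite{Delort}. Maspero constructed special perturbations for which all solutions grow \cite{Mas19}, introduced Mourre theory in this problem \cite{Mas22}, and proved genericity in dimension one \cite{Mas23}. The closest result to ours is \cite{LMR}. The stability results \cite{BGMR1,BGMR2} assume that the forcing frequencies are non-resonant, and so do not apply to \eqref{eq}.

The spectral theory of operators of order zero at energies with an escape function was developed in \cite{CdVSR,CdV,DZ}, and examples of embedded eigenvalues were given in \cite{Tao}. Diophantine energies were considered by Colin de Verdi\`ere and Li \cite{CdVL} for internal waves in a planar domain. In that model they are never eigenvalues, which shows that lower order terms matter.

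Several ideas below come from other subjects. Quasimodes on Diophantine tori go back to Lazutkin and to \cite{CdV77}, see also \cite{Popov}. The use of such tori to separate an energy surface appears in \cite{Shn,HSV}. To pass from quasimodes to eigenfunctions we use spectral averaging, as in the theory of Anderson localization \cite{DLS,SW,Howland}, and the uniform bounds follow the elimination of double resonances familiar in that theory, see e.g.\ \cite{GdB}. The contrast between measure and category is known for rank one perturbations \cite{Gordon,dRMS}, and we use that result in the proof of (a).

\subsection{Main result}

Write $y=(x,\xi)\in\R^4$ and $h_0:=|y|^2/2$, and let $\phi^t$ be the Hamiltonian flow of $h_0$. As in \cite{LMR}, $S^m$ is the space of symbols with $|\partial^\beta b|\le C_\beta\la y\ra^{2m-|\beta|}$, and $\Psi^m:=\Op(S^m)$. Thus $H_0\in\Psi^1$. We put $\{f,g\}:=\nabla_\xi f\cdot\nabla_xg-\nabla_xf\cdot\nabla_\xi g$ and $\T:=\R/2\pi\Z$. Functions on $\Sp^3$ are extended by homogeneity of degree zero. Fix $\mu\in(0,\frac12]$ and a smooth radial cutoff $\chi_0$ which vanishes near $0$ and equals $1$ for $|y|\ge1$.

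\begin{definition}[Perturbations]
$\cP$ is the Fr\'echet space of real symbols $v=\chi_0v_0+v_1$, with $v_0\in C^0(\T,C^\infty(\Sp^3))$ and $v_1\in C^0(\T,S^{-\mu})$. The \emph{averaged symbol} of $v$ is
\[
h:=\frac1{2\pi}\int_0^{2\pi}v_0(t,\phi^t(\cdot))\,dt\ \in C^\infty(\Sp^3).
\]
\end{definition}

Every real symbol of the class considered in \cite{LMR} is of this form for some $\mu$. Let $\cU(t)$ be the propagator of \eqref{eq} with $V=\Op(v)$, and let $U:=\cU(2\pi)$ be the monodromy operator. We denote by $\cH_{pp}$ the closed span of its eigenvectors, and by $P_c$ the projection on $\cH_{pp}^\perp$. Solutions with data in $\cH_{pp}$ are almost periodic in $L^2$. For $z\in\Sp^1$ put
\[
Z_z:=\{\zeta\in\Sp^3:\ e^{-2\pi\im h(\zeta)}=z\}.
\]
We call $z$ \emph{regular} if $dh\ne0$ on $Z_z$. The form $\alpha:=\frac12(\xi\cdot dx-x\cdot d\xi)$ is a contact form on $\Sp^3$. The \emph{characteristic foliation} of a surface $Z\subset\Sp^3$ is the singular foliation $\ker(\alpha|_Z)$.

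\begin{definition}[Convex and Diophantine components]
Let $z$ be regular. A connected component $Z$ of $Z_z$ is
\begin{itemize}
\item \emph{convex} if it has an escape function, that is a smooth real function $a$ on $\R^4\setminus\{0\}$, homogeneous of degree two, with $\{h,a\}>0$ on $Z$;
\item \emph{Diophantine} if it is a torus whose characteristic foliation is smoothly conjugate to the foliation of $\T^2$ directed by a vector $\omega$ with $|\omega\cdot l|\ge\gamma|l|^{-\tau}$ for some $\gamma,\tau>0$ and all $l\in\Z^2\setminus\{0\}$.
\end{itemize}
We define three sets of regular values:
\begin{align*}
\cC&:=\{z:\text{all components of $Z_z$ are convex}\},\\
\cK&:=\{z:Z_z\neq\emptyset\text{ and all its components are Diophantine}\},\\
\cT&:=\{z:\text{each component of $Z_z$ is convex or Diophantine}\}.
\end{align*}
We say that $h$ is \emph{tame} if $\cT$ has full Lebesgue measure.
\end{definition}

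To give a meaning to ``almost every'' we follow the idea of prevalence \cite{HSY}. We replace $V$ by
\begin{equation}\label{probe}
V+\lambda_1H_0^{-\mu}+\lambda_2H_0^{-16},\qquad \lambda=(\lambda_1,\lambda_2)\in\Lambda:=[-1,1]^2,
\end{equation}
and write $\cU_\lambda(t)$, $U_\lambda$ for the corresponding operators. This does not change $h$. Finally, $\Pi_N:=\one_{[0,N]}(H_0)$, and $\vol$ is the normalized measure on $\Sp^3$.

\begin{theorem}\label{main}
Let $v\in\cP$. There are a set $\Lambda_*\subset\Lambda$ of full measure and, for each $\e>0$, a compact set $\cK_\e\subset\cK$ with $|\cK\setminus\cK_\e|<\e$, such that the following holds for all $\lambda\in\Lambda_*$ and $s>0$.
\begin{itemize}
\item[(i)] {\bf Localization:} the spectrum of $U_\lambda$ in $\cK$ is pure point. Every eigenfunction with eigenvalue in $\cT$ is a Schwartz function.
\item[(ii)] {\bf Stability:} the projection $P_{\lambda,\e}:=\one_{\cK_\e}(U_\lambda)$ satisfies
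\begin{equation}\label{stab}
\sup_{t\in\R}\|\cU_\lambda(t)P_{\lambda,\e}u_0\|_s\le C_{s,\lambda,\e}\|u_0\|_{73s}.
\end{equation}
\item[(iii)] {\bf Instability:} if $u_0\in\cH^s$ and $\one_\cT(U_\lambda)P_cu_0\ne0$, then $\|\cU_\lambda(t)u_0\|_s\asymp t^s$ as $t\to+\infty$.
\item[(iv)] {\bf Dichotomy:} if $h$ is tame, then for every $u_0\in\cH^s$
\[
\|\cU_\lambda(t)u_0\|_s=o(t^s)\ \text{ if }u_0\in\cH_{pp},\qquad
\|\cU_\lambda(t)u_0\|_s\asymp t^s\ \text{ if }u_0\notin\cH_{pp}.
\]
\end{itemize}
Moreover the stable states have the classical density: as $N\to\infty$,
\begin{equation}\label{weyl}
\frac{\tr(\Pi_NP_{\lambda,\e})}{\tr\Pi_N}\longrightarrow\vol\{\zeta:\ e^{-2\pi\im h(\zeta)}\in\cK_\e\}\qquad\text{in }L^1(\Lambda).
\end{equation}
\end{theorem}

There is a simple sufficient condition for tameness. Let $Y_1,Y_2$ be any local frame of $\ker\alpha\subset T\Sp^3$. We say that $h$ is \emph{saddle free} if $\det(Y_iY_jh)>0$ wherever $Y_1h=Y_2h=0$. This does not depend on the frame, and it is a $C^2$-open condition. It holds for $h=\kappa(x_1^2+\xi_1^2)/|y|^2$ with $\kappa\neq0$.

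\begin{theorem}\label{open}
Every saddle free $h$ is tame. Furthermore, for every $\e>0$ there is a non-empty open set $\cO\subset\cP$, whose elements have saddle free averaged symbols, such that:
\begin{itemize}
\item[(a)] for $v$ in a residual subset of $\cO$, the spectrum of $U$ is purely absolutely continuous, and $\|\cU(t)u_0\|_s\asymp t^s$ for all $s>0$ and all nonzero $u_0\in\cH^s$;
\item[(b)] for every $v\in\cO$ and almost every $\lambda$, the operator $U_\lambda$ has no singular continuous spectrum, the dichotomy (iv) holds, and for some $\e'>0$
\[
\limsup_{N\to\infty}\frac{\tr(\Pi_NP_{\lambda,\e'})}{\tr\Pi_N}\ge1-\e .
\]
\end{itemize}
\end{theorem}

\begin{remark}
Formula \eqref{weyl} holds for every compact subset of $\cK$ (Proposition \ref{count}). Hence, for almost every $\lambda$, every arc $J$ with $|J\cap\cK|>0$ contains infinitely many eigenvalues, counted with multiplicity. We have not optimized the exponents $16$ and $73$.
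\end{remark}

\begin{remark}
We do not prove that a typical $h$ whose foliations have saddles is tame. For such symbols Theorem \ref{main} describes the part of the solution with quasi-energy in $\cT$, and says nothing about the rest.
\end{remark}

\noindent{\bf Plan of the paper.}
Section \ref{s:prel} collects the tools. In Section \ref{s:bar} we construct cutoffs which almost commute with $U$ at a Diophantine energy. In Section \ref{s:stab} we remove the resonances and prove the stability statements. Section \ref{s:grow} treats the convex components and completes the proof of Theorem \ref{main}. Theorem \ref{open} is proved in Section \ref{s:gen}, and the set $\cO$ is constructed in Appendix \ref{s:app}.

\section{Preliminaries and abstract results}\label{s:prel}

\subsection{Symbolic calculus and the monodromy operator}

We use freely the calculus of \cite{Shubin}. Modulo compact operators, the operators with symbol in $\chi_0b_0+S^{-\mu}$, $b_0\in C^\infty(\Sp^3)$, generate a $C^*$-algebra isomorphic to $C(\Sp^3)$ through the principal symbol $b_0$. For $w\in\cS'$, $\WF(w)\subset\Sp^3$ denotes the global wave front set, which is empty exactly when $w\in\cS$. We write $\|\cdot\|:=\|\cdot\|_0$.

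\begin{lemma}\label{mono}
Let $v\in\cP$.
\begin{itemize}
\item[(i)] $\cU(t)^{\pm1}$ is bounded on each $\cH^s$, $s\in\R$, locally uniformly in $t$. The same holds for $\cU_\lambda(t)$ with complex $\lambda$.
\item[(ii)] $U=\Op(b)$ with $b-\chi_0e^{-2\pi\im h}\in S^{-\mu}$.
\item[(iii)] For $s\geq 0$, $\|\cU(t)u\|_s\le C_s(\|u\|_s+|t|^s\|u\|)$.
\end{itemize}
The bounds are uniform for $v$ in bounded sets, and $v\mapsto U$ is continuous in operator norm.
\end{lemma}

\begin{proof}
By the exact Egorov theorem, $\tilde\cU(t):=e^{\im tH_0}\cU(t)$ solves $\im\partial_t\tilde\cU=\Op(\tilde v)\tilde\cU$, where $\tilde v(t):=v(t,\phi^t(\cdot))\in S^0$. The generator is bounded on each $\cH^s$, which gives (i) and the continuity in $v$.

The quantization of $\exp(-\im\int_0^t\tilde v)$ solves this equation modulo $\Psi^{-1}$. Solving the successive transport equations and summing asymptotically, we get a solution modulo $\Psi^{-\infty}$, which by Duhamel's formula differs from $\tilde\cU$ by a smoothing operator. Since $e^{-2\pi\im H_0}=1$, this proves (ii).

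For integer $s\geq1$ we have $[H_0^s,V]\in\Psi^{s-1}$, so $|\frac d{dt}\|u(t)\|_s|\le C\|u(t)\|_{s-1}$. By induction $\|(H_0+|t|)^s\cU(t)u\|\le C\|(H_0+|t|)^su\|$. Interpolation in $s$ gives (iii).
\end{proof}

By (ii), the essential spectrum of $U$ is $e^{-2\pi\im h(\Sp^3)}$, and $Uw=zw$ implies $\WF(w)\subset Z_z$. For $g\in S^{m}$,
\begin{equation}\label{comm}
U^*\Op(g)U-\Op(g)=\Op(2\pi\{\chi_0h,g\})\mod\Psi^{m-1-\mu}.
\end{equation}
By (i), it suffices to estimate Sobolev norms at the times $t=2\pi n$, $n\in\Z$.

\paragraph{Semiclassical calculus.}
A \emph{semiclassical operator} on $\R^2$ is a family $\Op(b_\hbar(\sqrt\hbar\,\cdot))$, $0<\hbar\le1$, with $b_\hbar$ bounded in $C_c^\infty(\R^4\setminus\{0\})$. After a dilation this is the usual $\hbar$-Weyl quantization, and we refer to \cite{Zworski} for microsupports and microlocal equalities. On compact subsets of $\R^4\setminus\{0\}$, the operator $\hbar H_0$ has symbol $h_0$ and $U$ has symbol $e^{-2\pi\im h}+O(\hbar^\mu)$. All estimates on symbols are meant in $C^\infty$. A point $\zeta\in\Sp^3$ is outside $\WF(w)$ if and only if $w=O(\hbar^\infty)$ microlocally near $\zeta$. On $T^*\T^2\ni(\theta,I)$ we use the $\hbar$-Weyl quantization $\mathrm{Op}_\hbar$.

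\begin{proposition}[see \cite{CdV77,Popov} and {\cite[Section 2]{HSV}}]\label{fio}
Let $D\subset\R^2$ be open, bounded and convex. Let $\Phi$ be a symplectic embedding of a neighbourhood of $\T^2\times\overline D$ into $\R^4\setminus\{0\}$, with $\Phi^*\alpha-I\cdot d\theta$ exact. There is a bounded family of Fourier integral operators $T:L^2(\T^2)\to L^2(\R^2)$ such that $T^*T=1$ microlocally in $\T^2\times D$ and $TT^*=1$ microlocally in $\Phi(\T^2\times D)$. The map $B\mapsto T^*BT$ identifies the semiclassical operators on these two sets modulo $O(\hbar^\infty)$. It transports microsupports by $\Phi$ and sends the symbol $b$ to $b\circ\Phi+O(\hbar)$.
\end{proposition}

In the references $T$ acts on Floquet periodic functions, with multipliers given by the Maslov class. Multiplication by a fixed exponential $e^{\im\vartheta\cdot\theta}$ reduces this to the periodic case and changes symbols by $O(\hbar)$.

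\subsection{Spectral theory}

The next two lemmas are versions of classical results. We include their short proofs.

\begin{lemma}[Spectral averaging]\label{aver}
Let $(j,\sigma)=(1,\mu)$ or $(2,16)$, and fix the other parameter in $[-1,1]$. For all Borel sets $S\subset\Sp^1$ and $\varphi\in\cH^{\sigma/2}$,
\[
\int_{-1}^1\|\one_S(U_\lambda)\varphi\|^2\,d\lambda_j\le C\,|S|\,\|\varphi\|_{\sigma/2}^2 ,
\]
with $C$ independent of the other parameter.
\end{lemma}

\begin{proof}
The operator $U_\lambda$ is entire in $\lambda_j$, and is a contraction for $\operatorname{Im}\lambda_j\le0$. For $|w|<1$ the function
\[
f(\lambda_j):=\operatorname{Re}\la(1+wU_\lambda)(1-wU_\lambda)^{-1}\varphi,\varphi\ra
\]
is therefore bounded and harmonic in the lower half plane, so $\int_\R f(\lambda_j)(1+\lambda_j^2)^{-1}d\lambda_j=\pi f(-\im)$. Take $\lambda_j=-\im$ and $\psi:=(1-wU_\lambda)^{-1}\varphi$. By Lemma \ref{mono}(i),
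\[
f(-\im)=\|\psi\|^2-|w|^2\|U_\lambda\psi\|^2\ge2\int_0^{2\pi}\|\cU_\lambda(t)\psi\|_{-\sigma/2}^2dt\ge c\|\psi\|_{-\sigma/2}^2 .
\]
On the other hand $f(-\im)=2\operatorname{Re}\la\psi,\varphi\ra-\|\varphi\|^2\le2\|\psi\|_{-\sigma/2}\|\varphi\|_{\sigma/2}$. Hence $f(-\im)\le\frac4c\|\varphi\|_{\sigma/2}^2$. For real $\lambda_j$, $f$ is the Poisson integral of the spectral measure of $\varphi$, evaluated at $\bar w$. So the averaged measure has a Poisson integral bounded by $C\|\varphi\|^2_{\sigma/2}$, and the same bound holds for its density.
\end{proof}

\begin{lemma}[Eigenfunction expansion]\label{expan}
For $u\in L^2$ there are a finite measure $\nu$ on $\Sp^1$ and a measurable family $w_z$, with $\|w_z\|_{-2}=1$ and $Uw_z=zw_z$ for $\nu$-almost every $z$, such that $f(U)u=\int f(z)w_z\,d\nu(z)$ for all bounded Borel $f$.
\end{lemma}

\begin{proof}
The operator $H_0^{-2}$ is Hilbert--Schmidt. For disjoint sets $S_j$, Cauchy--Schwarz gives
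\[
\sum_j\|\one_{S_j}(U)u\|_{-2}\le\sum_j\|H_0^{-2}\one_{S_j}(U)\|_{HS}\|\one_{S_j}(U)u\|\le\|H_0^{-2}\|_{HS}\|u\|.
\]
So the $\cH^{-2}$-valued measure $S\mapsto\one_S(U)u$ has finite variation $\nu$. Let $w_z$ be its Radon--Nikodym derivative. As $U$ is bounded on $\cH^{-2}$, we have $\int_S(U-z)w_z\,d\nu=0$ for every $S$.
\end{proof}

We also use the following two results.

\begin{theorem}[Mourre theory, \cite{ABCF,FRT}]\label{mourre}
Let $U$ be unitary and $A$ selfadjoint, with $U$ of class $C^2(A)$. Assume that on an open arc $J$ one has $\one_J(U)(U^*AU-A)\one_J(U)\ge c\one_J(U)+K$, with $c>0$ and $K$ compact. Then $U$ has no singular continuous spectrum in $J$.
\end{theorem}

\begin{theorem}[\cite{Gordon,dRMS}, {\cite[Chapter 10]{OPUC}}]\label{dms}
Let $U$ be unitary, and let $\varphi$ be a unit vector whose spectral measure has support $\Sp^1$. For a dense $G_\delta$ set of $\vartheta\in\R$, the spectral measure of $\varphi$ for $Ue^{-\im\vartheta\la\cdot,\varphi\ra\varphi}$ has no atoms.
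\end{theorem}

\subsection{Characteristic foliations}\label{s:fol}

A regular component with Morse--Smale characteristic foliation is convex, and any regular level can be made Morse--Smale by a $C^\infty$-small perturbation of $h$; see \cite{Giroux}, \cite{CdV} and \cite[Sections 3 and 4]{LMR}. Convexity is an open condition in $(h,z)$. The map $v\mapsto h$ has the continuous linear right inverse $h\mapsto(\chi_0h)\circ\phi^{-t}$. So, for each $z$, the set $\{v:z\in\cC\}$ is open and dense in $\cP$.

A nonsingular foliation of the torus without closed leaves has a closed transversal which meets every leaf. Its return map is a circle diffeomorphism with irrational rotation number. If this number is Diophantine, the return map is $C^\infty$-conjugate to a rotation \cite{Herman,Yoccoz}, and the torus is Diophantine in our sense. In particular $\cK$ and $\cT$ are Borel sets.

\section{Construction of the barriers}\label{s:bar}

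In this section $U=U_\lambda$, and all constants are uniform in $\lambda\in\Lambda$. Our goal is the following result.

\begin{proposition}\label{barrier}
Let $Z$ be a Diophantine component of $Z_z$, and put $\hat Z:=\{r\zeta:\zeta\in Z,\ 1\le r\le2\}$. For each $k\in\N$ and small $\hbar$ there are semiclassical operators $F,F'$ such that
\begin{equation}\label{inter}
\|(U-z)F-F'(U-z)\|_{\cH^{-k}\to L^2}\le C_k\hbar^k .
\end{equation}
Both are microlocally equal to $1$ on a neighbourhood of $\hat Z$, and have microsupport in a compact subset of a prescribed conic neighbourhood of $Z$. These two sets do not depend on $k$.
\end{proposition}

\subsection{A normal form on the torus}

\begin{lemma}\label{nf}
Let $\omega$ be Diophantine, $L:=\omega\cdot\hbar D_\theta$, and $R:=\mathrm{Op}_\hbar(r)$, where $r=O(\hbar^\mu)$ is real and supported in a fixed compact set. Let $\chi\in C_c^\infty(\R^2)$ and $k\in\N$. There is a semiclassical operator $F_0$ with $\|[L+R,F_0]\|\le C_k\hbar^k$, whose microsupport lies in $\T^2\times\supp\chi$ and which is microlocally equal to $1$ over the interior of $\{\chi=1\}$.
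\end{lemma}

\begin{proof}
Suppose that $L+R$ has been unitarily conjugated, modulo $O(\hbar^\infty)$, to $L+n_j(\hbar D_\theta)+\mathrm{Op}_\hbar(r_j)$, with real compactly supported symbols $n_j=O(\hbar^\mu)$ and $r_j=O(\hbar^{j\mu})$. This holds for $j=1$ with $n_1=0$. Let $\bar r_j(I)$ be the mean of $r_j$ in $\theta$. By the Diophantine condition, the equation
\[
\omega\cdot\partial_\theta x_j=\bar r_j-r_j
\]
has a real, compactly supported solution $x_j=O(\hbar^{j\mu})$. Put $X_j:=\mathrm{Op}_\hbar(x_j)$, so that $\frac\im\hbar[L,X_j]=\mathrm{Op}_\hbar(\bar r_j-r_j)$. Each application of $\frac\im\hbar[\,\cdot\,,X_j]$ gains a factor $\hbar^{j\mu}$ on the symbol. The Lie expansion of $e^{-\im X_j/\hbar}(\cdot)e^{\im X_j/\hbar}$ is therefore asymptotic, and it gives the claim for $j+1$ with $n_{j+1}=n_j+\bar r_j$.

Stop when $j\mu\ge k$. Let $W$ be the product of the unitary operators used, so that $W^*(L+R)W$ is a Fourier multiplier up to $O(\hbar^k)$. Then $F_0:=W\chi(\hbar D_\theta)W^*$ satisfies the commutator bound. The other properties follow from the Lie expansion of $F_0$, whose terms are local in $\chi$.
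\end{proof}

\subsection{Proof of Proposition \ref{barrier}}

\noindent\underline{Step 1: coordinates.}
Choose a parametrization $\zeta:\T^2\to Z$ which linearizes the foliation. Then $\zeta^*\alpha=g(\theta)\,\eta\cdot d\theta$, with $g>0$ and a constant vector $\eta\perp\omega$. Consider the hypersurface $C':=\{I=\varrho\eta,\ \varrho>0\}$ of $T^*\T^2$. The map
\[
(\theta,\varrho\eta)\longmapsto(\varrho/g(\theta))^{1/2}\zeta(\theta)
\]
is a diffeomorphism from $C'$ to the cone $\R_+Z$, and it pulls $\alpha$ back to $I\cdot d\theta$. By the coisotropic neighbourhood theorem \cite{Gotay}, it extends to a symplectic diffeomorphism $\Phi$ between neighbourhoods of the two hypersurfaces. Let $D$ be a thin convex neighbourhood of a segment of $\R_+\eta$, so long that $\Phi(\T^2\times D)\supset\hat Z$. The closed form $\Phi^*\alpha-I\cdot d\theta$ restricts to zero on $C'$, so it is exact. Let $T$ be given by Proposition \ref{fio}.

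\smallskip
\noindent\underline{Step 2: reduction to the model.}
Consider the selfadjoint operator
\[
P:=\tfrac1{2\im}(\bar zU-zU^*)=Y(U-z),\qquad Y:=\tfrac1{2\im}\bar zU^*(U+z).
\]
If $D$ is thin enough, $Y$ is elliptic on $\Phi(\T^2\times D)$. The principal symbol $p_0=\operatorname{Im}(\bar ze^{-2\pi\im h})$ of $P$ vanishes to exactly first order on $\R_+Z$. Changing the sign of $\omega$ if needed, we can write $p_0\circ\Phi=q^{-2}\,\omega\cdot I$ on $\T^2\times D$, with $q$ smooth and positive. Extend $q$ to a positive symbol which is constant for large $I$. Then $Q:=\mathrm{Op}_\hbar(q)$ is selfadjoint, and invertible for small $\hbar$. The selfadjoint operator $QT^*PTQ$ has symbol $\omega\cdot I+O(\hbar^\mu)$ on $\T^2\times D$. After shrinking $D$ slightly,
\begin{equation}\label{model}
QT^*PTQ=L+R\quad\text{microlocally in }\T^2\times D,
\end{equation}
with $R$ as in Lemma \ref{nf}.

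\smallskip
\noindent\underline{Step 3: conclusion.}
Take $\chi\in C_c^\infty(D)$ equal to $1$ near the projection of $\Phi^{-1}(\hat Z)$, and let $F_0$ be given by Lemma \ref{nf} with $2k$ in place of $k$. Define, modulo $O(\hbar^\infty)$, the semiclassical operators
\[
F:=TQF_0Q^{-1}T^*,\qquad F'':=TQ^{-1}F_0QT^*,\qquad F':=Y^{-1}F''Y,
\]
where $Y^{-1}$ is a microlocal inverse. By \eqref{model}, $PF-F''P=TQ^{-1}[L+R,F_0]Q^{-1}T^*+O(\hbar^\infty)$. Hence $(U-z)F-F'(U-z)$ is $O(\hbar^{2k})$ on $L^2$. It has compact microsupport, so \eqref{inter} follows. \qed

\subsection{Cutting an eigenfunction}

When all the components are Diophantine, we can separate the low modes from the high ones.

\begin{lemma}\label{cut}
For every $\e>0$ there are a compact set $\cK_\e\subset\cK$ with $|\cK\setminus\cK_\e|<\e$, and numbers $m_k$, with the following property. Let $z\in\cK_\e$, $\lambda\in\Lambda$, $k\in\N$ and $N\ge m_k$. If $\psi\in L^2$ and $U_\lambda\psi=z\psi$, there is $\psi_N\in\Ran\Pi_{N^2}$ such that
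\[
\Pi_N\psi_N=\Pi_N\psi,\qquad\|(U_\lambda-z)\psi_N\|\le N^{-k}\|\psi\|_{-2}.
\]
\end{lemma}

\begin{proof}
Let $B_{k,m}$ be the set of $z\in\Sp^1$ with the following property: for all $\lambda\in\Lambda$, $N\ge m$ and $w\in L^2$, there is $w'\in\Ran\Pi_{N^2}$ with
\begin{equation}\label{cut2}
\Pi_Nw'=\Pi_Nw,\quad\|w'\|\le m\|w\|,\quad\|(U_\lambda-z)w'\|\le m\|(U_\lambda-z)w\|+N^{-k}\|w\|_{-2}.
\end{equation}
These sets increase with $m$. They are closed, because $w'$ ranges in a compact set. We claim that $\cK\subset\bigcup_mB_{k,m}$ for each $k$. The lemma follows by choosing $m_k$ with $|\cK\setminus B_{k,m_k}|<2^{-k-1}\e$ for $k\geq1$, and a large compact subset $\cK_\e$ of $\cK\cap\bigcap_kB_{k,m_k}$.

Fix $z\in\cK$ and put $\hbar:=1/(2N)$. Apply Proposition \ref{barrier}, with $k+2$ in place of $k$, to each component of $Z_z$, using disjoint conic neighbourhoods. Let $F,F'$ be the sums of the resulting operators. Let $G:=g(\hbar H_0)$, where $g$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[\frac32,\infty)$. For $\tilde F:=G+F(1-G)$, \eqref{inter} gives
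\[
(U-z)\tilde F=\big(G+F'(1-G)\big)(U-z)+(1-F')[U,G]+O_{\cH^{-2}\to L^2}(\hbar^{k+2}).
\]
The microsupport of $(1-F')[U,G]$ lies in $\{1\le h_0\le\frac32\}$ and avoids the cone over $Z_z$. There $U-z$ is elliptic, so this term equals $F'''(U-z)+O(\hbar^\infty)$ for a semiclassical operator $F'''$. Finally, $\Pi_N(1-\tilde F)$ and $(1-\Pi_{N^2})\tilde F$ are $O(\hbar^\infty)$ from $\cH^{-2}$ to $L^2$. Thus $w':=\Pi_Nw+(\Pi_{N^2}-\Pi_N)\tilde Fw$ satisfies \eqref{cut2} for large $m$.
\end{proof}

\section{Stability for almost every perturbation}\label{s:stab}

\subsection{Elimination of the resonances}

For integers $n\ge2$ let $\cE_n:=\Ran(\Pi_{n^6}-\Pi_n)$, a space of dimension at most $n^{12}$. Define
\[
\cR_n:=\{z\in\Sp^1:\ \|(U_{(\lambda_1,0)}-z)\psi\|\le n^{-15}\text{ for some unit vector }\psi\in\cE_n\}.
\]
Let $\cR_n^+$ be its closed $n^{-15}$-neighbourhood, and $\cR_\infty:=\limsup_n\cR_n$. These sets depend on $\lambda_1$ but not on $\lambda_2$. By Duhamel's formula, $\|(U_\lambda-U_{(\lambda_1,0)})\psi\|\le C\|\psi\|_{-16}$. So, for large $n$ and $z\notin\cR_n$,
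\begin{equation}\label{high}
\|(U_\lambda-z)\psi\|\ge\tfrac12n^{-15}\|\psi\|\qquad\forall\psi\in\cE_n .
\end{equation}

\begin{lemma}\label{res}
For almost every $\lambda\in\Lambda$ one has $\one_{\cR_\infty}(U_\lambda)=0$, and there is $n_0$ such that, for $n\ge n_0$ and $z\in\cR_n$,
\begin{equation}\label{low}
\|(U_\lambda-z)\psi\|\ge\tfrac12n^{-15}\|\psi\|\qquad\forall\psi\in\Ran\Pi_{n^{1/18}} .
\end{equation}
\end{lemma}

\begin{proof}
By Chebyshev's inequality, if a unit vector satisfies $\|(U-z)\psi\|\le\delta$, its spectral measure gives mass at least $\frac34$ to the closed $2\delta$-neighbourhood of $z$. The measure $S\mapsto\tr\big((\Pi_{n^6}-\Pi_n)\one_S(U_{(\lambda_1,0)})\big)$ has total mass at most $n^{12}$. It gives mass at least $\frac34$ to the $4n^{-15}$-neighbourhood of each point of $\cR_n^+$. By Fubini's theorem, $|\cR_n^+|\le Cn^{-3}$.

Now put
\[
\tau_n(\lambda):=\tr\big(\Pi_{n^{1/18}}\one_{\cR_n^+}(U_\lambda)\big).
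\]
This function is upper semicontinuous, since $\{(\lambda_1,z):z\in\cR_n^+\}$ is closed. The range of $\Pi_M$ is spanned by at most $M^2$ Hermite functions $\varphi$, each with $\|\varphi\|_8^2\le M^{16}$. Lemma \ref{aver} in the variable $\lambda_2$ gives $\int_\Lambda\tau_n\le Cn^{-3}\cdot n=Cn^{-2}$. Hence $\sum_n\tau_n(\lambda)<\infty$ almost everywhere.

For such $\lambda$, the Borel--Cantelli lemma shows that the spectral measure of each Hermite function vanishes on $\cR_\infty$. If \eqref{low} fails for some $z\in\cR_n$, then $\tau_n(\lambda)\ge\frac34$, which happens for finitely many $n$ only.
\end{proof}

We let $\Lambda_*$ be the set given by Lemma \ref{res}. If $h$ is tame we also require $\one_{\Sp^1\setminus\cT}(U_\lambda)=0$, which holds almost everywhere by Lemma \ref{aver}. In the rest of the section we write $U=U_\lambda$.

\subsection{Pure point spectrum and uniform bounds}

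\begin{lemma}\label{hypo}
Let $z\notin\cR_\infty$, and let $Z$ be a Diophantine component of $Z_z$. If $w\in\cS'$ and $Uw=zw$, then $\WF(w)\cap Z=\emptyset$.
\end{lemma}

\begin{proof}
For large $k$ we have $w\in\cH^{-k}$, and \eqref{inter} gives $(U-z)Fw=O(\hbar^k)$. Put $n:=\lfloor\hbar^{-1/2}\rfloor$. The microsupport of $F$ is a compact subset of $\R^4\setminus\{0\}$, so $Fw\in\cE_n$ up to $O(\hbar^\infty)$. For small $\hbar$ we have $z\notin\cR_n$, and \eqref{high} gives $\|Fw\|=O(\hbar^{k-8})$. Since $F=1$ microlocally on a neighbourhood of $Z$ independent of $k$, the claim follows.
\end{proof}

\begin{proposition}\label{loc}
For $\lambda\in\Lambda_*$, the spectrum of $U$ in $\cK$ is pure point, and \eqref{stab} holds.
\end{proposition}

\begin{proof}
Apply Lemma \ref{expan} to $u\in\Ran\one_\cK(U)$. The measure $\nu$ is carried by $\cK\setminus\cR_\infty$. For $z$ in this set, Lemma \ref{hypo} gives $\WF(w_z)=\emptyset$, so $z$ is an eigenvalue. Thus $\nu$ is carried by a countable set, and $u\in\cH_{pp}$.

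Let now $\psi$ be an eigenfunction with eigenvalue $z\in\cK_\e$. We claim that, for all $k$ and $n$,
\begin{equation}\label{double}
\|(\Pi_{n^3}-\Pi_{n^2})\psi\|\,\|\Pi_{n^{1/36}}\psi\|\le C_kn^{-k}\|\psi\|_{-2}^2,
\end{equation}
with $C_k$ independent of $\psi$. Each factor is at most $n^6\|\psi\|_{-2}$. So it is enough to show that, for large $n$, one of them is $O(n^{-\infty})\|\psi\|_{-2}$, uniformly in $\psi$. We use the vectors $\psi_N$ of Lemma \ref{cut}.
\begin{itemize}
\item If $z\notin\cR_n$, apply \eqref{high} to $\psi_{n^3}-\psi_n$. This vector lies in $\cE_n$, and $\Pi_{n^3}-\Pi_{n^2}$ maps it to $(\Pi_{n^3}-\Pi_{n^2})\psi$. This bounds the first factor.
\item If $z\in\cR_n$, apply \eqref{low} to $\psi_{n^{1/36}}$. This bounds the second factor.
\end{itemize}
Sum \eqref{double} over an orthonormal eigenbasis of $\Ran P_{\lambda,\e}$. Since $\sum\|\psi\|_{-2}^2\le\tr H_0^{-4}<\infty$, we get
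\[
\sup_{j\in\Z}\|(\Pi_{n^3}-\Pi_{n^2})U^jP_{\lambda,\e}\Pi_{n^{1/36}}\|\le C_kn^{-k}.
\]
For large $l$ and $n:=\lfloor2^{l/2}\rfloor$ we have $(2^l,2^{l+1}]\subset(n^2,n^3]$. Splitting $u_0$ at the frequency $n^{1/36}$,
\[
2^{ls}\|(\Pi_{2^{l+1}}-\Pi_{2^l})U^jP_{\lambda,\e}u_0\|\le Cn^{2s}\big(C_kn^{-k}+n^{-73s/36}\big)\|u_0\|_{73s}.
\]
For $k>2s$ this is summable in $l$, uniformly in $j$.
\end{proof}

\subsection{Density of the stable states}

\begin{proposition}\label{count}
Formula \eqref{weyl} holds with $\cK_\e$ replaced by any compact set $S\subset\cK$.
\end{proposition}

\begin{proof}
Let $\varphi_y$ be the normalized Gaussian coherent state centred at $y$. For $b\in S^0$ one has $\|(\Op(b)-b(y))\varphi_y\|\le C\la y\ra^{-1}$, as one sees by translating $y$ to the origin. Fix $\zeta\in\Sp^3$, and put $z_\zeta:=e^{-2\pi\im h(\zeta)}$ and $\delta:=r^{-2\mu}$, where $r\ge1$. Since $\mu\le\frac12$, Lemma \ref{mono}(ii) gives
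\[
\|(U_\lambda-z_\zeta)\varphi_{r\zeta}\|\le C\delta,\qquad\text{and moreover}\qquad\|\varphi_{r\zeta}\|_{\mu/2}^2\le C\delta^{-1}.
\]
If $z_\zeta\notin S$, the first bound shows that $\|\one_S(U_\lambda)\varphi_{r\zeta}\|\to0$ as $r\to\infty$, uniformly in $\lambda$.

Suppose next that $z_\zeta$ is a density point of $S$. Let $J$ be the arc $\{|z-z_\zeta|\le M\delta\}$. We use Chebyshev's inequality outside $J$, and Lemma \ref{aver} in the variable $\lambda_1$ on $J\setminus S$:
\[
\int_\Lambda\|(1-\one_S(U_\lambda))\varphi_{r\zeta}\|^2d\lambda\le\frac C{M^2}+\frac{C|J\setminus S|}{\delta}.
\]
Letting $r\to\infty$ and then $M\to\infty$, we see that the left side tends to zero. As $S$ consists of regular values, the two cases cover almost every $\zeta$. So for almost every $\zeta$
\begin{equation}\label{coh}
\|\one_S(U_\lambda)\varphi_{r\zeta}\|^2\longrightarrow\one_S(z_\zeta)\quad\text{in }L^1(\Lambda).
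\end{equation}
The operator $(2\pi)^{-2}\int_{h_0\le N}\la\cdot,\varphi_y\ra\varphi_y\,dy$ acts on the eigenspace $\{H_0=n\}$ as multiplication by $\frac1{n!}\int_0^Nt^ne^{-t}dt$. Hence it differs from $\Pi_N$ by $o(N^2)$ in trace norm, while $\tr\Pi_N\sim N^2/2$. We conclude by \eqref{coh} and dominated convergence.
\end{proof}

\section{Growth of Sobolev norms outside the point spectrum}\label{s:grow}

\subsection{Regularity of the eigenfunctions}

The next lemma is an analogue of results of \cite{DZ,CdV}, localized on one component.

\begin{lemma}\label{reg}
Let $Z$ be a convex component of $Z_z$. If $w\in L^2$ and $Uw=zw$, then $\WF(w)\cap Z=\emptyset$.
\end{lemma}

\begin{proof}
Apply to $w$ a conic cutoff of order zero, equal to $1$ near $Z$ and to $0$ near the other components. We get $w'\in L^2$ with $\WF(w')\subset Z$ and $f:=(U-z)w'\in\cS$. It suffices to show that $w'\in\cH^{s-\mu/2}$ implies $w'\in\cH^s$, for each $s\ge\mu/2$.

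Let $a$ be an escape function on $Z$. For $\delta,\kappa\in(0,1)$ put
\[
b:=(a^2+\delta h_0^2)^{1/2},\qquad\rho_\kappa:=\chi_0\,b^s(1+\kappa b)^{-s},\qquad g_\kappa:=a\rho_\kappa^2 .
\]
For $|y|\geq1$,
\[
\{h,g_\kappa\}=\rho_\kappa^2\Big(\{h,a\}+\frac{2s}{1+\kappa b}\cdot\frac{a^2\{h,a\}+\delta ah_0\{h,h_0\}}{b^2}\Big).
\]
Since $\delta|a|h_0\le\sqrt\delta\,b^2$, we can fix $\delta$ so that $\{h,g_\kappa\}\ge c\rho_\kappa^2$ on a conic neighbourhood of $Z$, uniformly in $\kappa$. The symbols $g_\kappa$ are bounded in $S^{2s+1}$, and each of them belongs to $S^1$. With $G:=\Op(g_\kappa)$,
\[
\la(U^*GU-G)w',w'\ra=2\operatorname{Re}\la zw',Gf\ra+\la Gf,f\ra .
\]
To justify this identity, replace $g_\kappa$ by $g_\kappa/(1+\kappa'h_0)$ and let $\kappa'\to0$. The operators on the left stay bounded by \eqref{comm}, and converge weakly. The right side is bounded uniformly in $\kappa$. By \eqref{comm} and the sharp G\aa rding inequality,
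\[
\|\Op(\rho_\kappa)w'\|^2\le C\|w'\|_{s-\mu/2}^2+C_{w'} .
\]
Letting $\kappa\to0$ we obtain $w'\in\cH^s$.
\end{proof}

\subsection{The lower bound}

Call $z$ \emph{admissible} if it is regular and every tempered solution of $Uw=zw$ has its wave front set in the union of the convex components of $Z_z$. All points of $\cC$ are admissible. For $U=U_\lambda$, so are all points of $\cT\setminus\cR_\infty$, by Lemma \ref{hypo}. Note that an admissible level may have both convex and Diophantine components, and then there is no Mourre estimate.

\begin{proposition}\label{grow}
Let $\mathcal G$ be a Borel set of admissible points. If $s>0$, $u\in\cH^s$ and $\one_{\mathcal G}(U)P_cu\ne0$, then $\|U^nu\|_s\ge cn^s$ for some $c>0$ and all large $n$.
\end{proposition}

\begin{proof}
\underline{Step 1: choice of a component of $u$.}
Let $z$ be admissible. Choose $a$, homogeneous of degree two, with $2\pi\{h,a\}>2$ on the convex components of $Z_z$ and $a=0$ near the others. Choose $\theta\in C^\infty(\Sp^3,\R)$ equal to $0$ near the convex components and to $2$ near the others. Then
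\begin{equation}\label{pos}
2\pi\{h,a\}+\theta^2>1\quad\text{on }Z_{z'}\text{ for all }z'\in J,
\end{equation}
for some closed arc $J\ni z$. Moreover $\Theta:=\Op(\chi_0\theta)$ maps every tempered solution of $Uw=zw$ into $\cS$. Condition \eqref{pos} is open in $a$, and a countable family of cutoffs separates all pairs of disjoint compact sets. So countably many triples $(a,\theta,J)$ are enough to serve all admissible $z$.

Expand $u$ by Lemma \ref{expan}. By countable additivity there are a triple $(a,\theta,J)$ and a Borel set $S\subset J$, containing no eigenvalue, such that $\one_S(U)u\ne0$ and $\sup_{z\in S}\|\Theta w_z\|_1<\infty$. Let $u'$ be the normalization of $\one_S(U)u$. The expansion shows that $\sup_n\|\Theta U^nu'\|_1<\infty$, and so
\[
\|\Theta U^nu'\|^2\le C\|H_0^{-1}\Theta U^nu'\|.
\]
As $u'\perp\cH_{pp}$ and $H_0^{-1}\Theta$ is compact, the RAGE theorem implies that $\|\Theta U^nu'\|^2\to0$ in Ces\`aro mean.

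\smallskip
\noindent\underline{Step 2: a positive commutator.}
Put $A:=\Op(\chi_0a)$ and $B:=U^*AU-A$. Let $g\ge0$ be a continuous function on $\Sp^1$ which vanishes exactly on $J$. By \eqref{comm} and \eqref{pos}, the principal symbol of $B+\Theta^2+Cg(U)$ is larger than $1$ when $C$ is large. Hence
\begin{equation}\label{mou}
\one_J(U)(B+\Theta^2)\one_J(U)\ge\one_J(U)+K,\qquad K\text{ compact}.
\end{equation}
By Step 1 and the RAGE theorem,
\[
\liminf_{n\to\infty}\frac1n\sum_{j<n}\la BU^ju',U^ju'\ra\ge1 .
\]
Let $\varphi\in\cS$ be a unit vector with $\|\varphi-u'\|\le\delta$. For $\varphi$ the sum telescopes. Since $B$ is bounded, for small $\delta$ we get $\liminf_n\frac1n\la AU^n\varphi,U^n\varphi\ra\ge\frac12$.

\smallskip
\noindent\underline{Step 3: conclusion.}
The operator $AH_0^{-1}$ is bounded, and Lemma \ref{mono}(iii) gives $\limsup_n\frac1n\|U^n\varphi\|_1\le C$, with $C$ independent of $\varphi$. For $c>0$,
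\[
\la AU^n\varphi,U^n\varphi\ra\le\|AU^n\varphi\|\,\|(1-\Pi_{cn})U^n\varphi\|+\|A\Pi_{cn}\| ,
\]
and $\|A\Pi_{cn}\|\le Ccn$. So there is $c>0$, independent of $\delta$, with $\liminf_n\|(1-\Pi_{cn})U^n\varphi\|\ge c$. Take $\delta<c/4$. Since $u'$ lies in the cyclic subspace of $u$, there is a trigonometric polynomial $f$ with $\|f(U)u-u'\|<c/4$. The operator $f(U)$ is bounded on $\cH^s$, so for large $n$
\[
C\|U^nu\|_s\ge\|U^nf(U)u\|_s\ge(cn)^s\|(1-\Pi_{cn})U^nf(U)u\|\ge\tfrac c4(cn)^s .\qedhere
\]
\end{proof}

For $z\in\cC$ we may take $\theta=0$, with $z$ in the interior of $J$, and then \eqref{mou} is a Mourre estimate. The operator $A\in\Psi^1$ is essentially selfadjoint on $\cS$ by Nelson's commutator theorem, and its iterated commutators with $U$ are bounded. By Theorem \ref{mourre},
\begin{equation}\label{nosc}
U\text{ has no singular continuous spectrum in }\cC .
\end{equation}

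\subsection{Proof of Theorem \ref{main}}

Let $\lambda\in\Lambda_*$. The first part of (i), item (ii) and formula \eqref{weyl} are Propositions \ref{loc} and \ref{count}. By Lemma \ref{res} no eigenvalue lies in $\cR_\infty$. So Lemmas \ref{hypo} and \ref{reg} show that eigenfunctions with eigenvalue in $\cT$ have empty wave front set, which completes (i). Item (iii) follows from Proposition \ref{grow} with $\mathcal G=\cT\setminus\cR_\infty$, and from Lemma \ref{mono}(iii).

If $h$ is tame, then $\one_\cT(U_\lambda)=1$, and (iii) applies to every $u_0\notin\cH_{pp}$. Let $u_0\in\cH_{pp}\cap\cH^s$ and $\delta>0$. Write $u_0=u_1+u_2$, where $u_1$ is a finite sum of eigenfunctions and $\|u_2\|<\delta$. By (i), $u_2\in\cH^s$ and the solution with datum $u_1$ is bounded in $\cH^s$. Lemma \ref{mono}(iii) gives $\limsup_{t\to\infty}t^{-s}\|\cU_\lambda(t)u_0\|_s\le C_s\delta$, and $\delta$ is arbitrary. \qed

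\section{Genericity in measure and in category}\label{s:gen}

\subsection{Saddle free symbols are tame}

Let $h$ be saddle free. By Sard's theorem it suffices to show that, for almost every regular value $E$, each component of $\{h=E\}$ is convex or Diophantine.

\smallskip
\noindent\underline{Topology of the levels.}
The characteristic foliation is locally directed by $(Y_1h)Y_2-(Y_2h)Y_1$. At a zero of this field, the linearization along the level has determinant $\det(Y_iY_jh)>0$ and trace $-[Y_1,Y_2]h$. The trace is nonzero because $dh\ne0$. So all singular points are hyperbolic sinks or sources. By the Poincar\'e--Hopf theorem each component is a sphere, or a torus without singular points.

\smallskip
\noindent\underline{Monotonicity.}
Away from the singular points, identify nearby levels by the flow of a vector field $Y\in\ker\alpha$ with $Yh=1$. In these coordinates $\alpha$ is a family of one-forms $\beta_E$ on a fixed surface, with no $dE$ term. The contact condition reads $\beta_E\wedge\partial_E\beta_E\ne0$, so the direction of the foliation turns strictly monotonically with $E$. By the variational equation, every return map $f_E$ to a transversal satisfies $\partial_Ef_E\ne0$.

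\smallskip
\noindent\underline{Closed leaves.}
Near a closed leaf, the solutions of $f_E(x)=x$ therefore form a graph $E=e(x)$. The leaf through $x$ is non-hyperbolic exactly when $e'(x)=0$. Countably many such graphs account for all closed leaves, as one sees by bounding the length from above and the distance to the singular points from below. By Sard's theorem, for almost every $E$ all closed leaves are hyperbolic.

For such $E$, consider a sphere, or a torus with a closed leaf. By the Poincar\'e--Bendixson theorem, applied in the second case after cutting along the leaf, each limit set is an attracting or repelling point or cycle. These are finite in number by compactness. So the foliation is Morse--Smale and the component is convex.

\smallskip
\noindent\underline{Tori without closed leaves.}
These are covered by countably many families of tori, each with a global transversal $\R/\Z$ and return maps $f_E$, where $E$ runs in a compact interval. We may assume that the lifts satisfy $\partial_Ef_E\ge c>0$. Then also $\partial_Ef_E^q\ge c$ for $q\ge1$. Let $\rho(E)$ be the rotation number. The following argument gives a version of a theorem of Tsujii \cite{Tsujii}.

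Suppose that $0<\rho(E)-p/q\le q^{-4}$. The mean of $f_E^q(x)-x-p$ for an invariant probability measure is $q\rho(E)-p$, so $f_E^q(x)-x-p\le q^{-3}$ at some point. Hence $\rho(E-q^{-3}/c)\le p/q$, if this parameter is still in the interval. As $\rho$ is monotone, these values of $E$ lie in a set of measure $O(q^{-3})$. The case $0<p/q-\rho(E)\le q^{-4}$ is symmetric. For each $q$ there are $O(q)$ relevant values of $p$, and $\sum q^{-2}<\infty$. By the Borel--Cantelli lemma, $\rho(E)$ is rational or Diophantine for almost every $E$. In the Diophantine case the torus is Diophantine, by Section \ref{s:fol}. This proves the first assertion of Theorem \ref{open}. \qed

\subsection{Proof of Theorem \ref{open}}

The set $\cO$ is given by the following lemma, proved in Appendix \ref{s:app}.

\begin{lemma}\label{ex}
For every $\e>0$ there is a non-empty open set of saddle free functions $h\in C^\infty(\Sp^3)$ such that:
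\begin{itemize}
\item[(i)] $Z_z\ne\emptyset$ for all $z\in\Sp^1$;
\item[(ii)] each regular $Z_z$ is either a single torus or a union of spheres;
\item[(iii)] $\vol\{\zeta:e^{-2\pi\im h(\zeta)}\in\cK\}>1-\e$.
\end{itemize}
\end{lemma}

Let $\cO$ be the set of $v\in\cP$ whose averaged symbol lies in this open set. By (i) the spectrum of $U$ is $\Sp^1$, and by (ii) we have $\cT=\cC\cup\cK$.

\smallskip
\noindent{\bf Proof of (b).}
For $\lambda\in\Lambda_*$ the spectral measure of $U_\lambda$ is carried by $\cC\cup\cK$. By \eqref{nosc} and Theorem \ref{main} it has no singular continuous part, and the dichotomy holds. Since $\cK$ consists of regular values, (iii) remains true with $\cK_{\e'}$ in place of $\cK$ when $\e'$ is small. The convergence in \eqref{weyl} holds almost everywhere along a subsequence, which gives the bound on the density.

\smallskip
\noindent{\bf Proof of (a).}
We first record how to perturb $U$. Let $W$ be selfadjoint, of finite rank, with range in $\cS$. Take a real $\beta\in C_c^\infty(0,2\pi)$ with $\int\beta=1$, and add to $V$ the periodic extension of $\beta(t)\cU(t)W\cU(t)^*$. The new propagator on $[0,2\pi]$ is $\cU(t)\exp(-\im W\int_0^t\beta)$. So the new monodromy is $Ue^{-\im W}$, and $h$ is unchanged. This perturbation tends to zero in $\cP$ if $W\to0$ with range in a fixed finite dimensional space.

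For a Hermite function $\varphi$ and $m\in\N$, define
\[
\cO_{\varphi,m}:=\Big\{v\in\cO:\|\one_{\Sp^1\setminus\cC}(U)\varphi\|<\tfrac1m\Big\},\qquad
\cO'_{\varphi,m}:=\Big\{v\in\cO:\sup_z\|\one_{\{z\}}(U)\varphi\|<\tfrac1m\Big\}.
\]
The spectral measure of $\varphi$ is weakly continuous in $v$, and $\{(v,z):z\notin\cC\}$ is closed. So both quantities are upper semicontinuous in $v$, and the two sets are open. We show that they are dense in $\cO$.

\smallskip
\noindent\underline{Density of $\cO_{\varphi,m}$.}
By Section \ref{s:fol} and Baire's theorem, a small perturbation of $v$ makes $\cC$ dense in $\Sp^1$. Next apply \eqref{probe} with a small $\lambda\in\Lambda_*$. The range of $\one_{\Sp^1\setminus\cC}(U)$ is now spanned by orthonormal Schwartz eigenfunctions $\psi_1,\psi_2,\dots$, with eigenvalues $z_1,z_2,\dots$ Choose $n$ with $\sum_{j>n}|\la\varphi,\psi_j\ra|^2<m^{-2}$, and small numbers $\vartheta_j$ with $z_je^{-\im\vartheta_j}\in\cC$. The perturbation associated with $W=\sum_{j\le n}\vartheta_j\la\cdot,\psi_j\ra\psi_j$ moves the first $n$ eigenvalues into $\cC$, and leaves $U$ unchanged on the orthogonal complement of $\psi_1,\dots,\psi_n$. The resulting symbol is in $\cO_{\varphi,m}$.

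\smallskip
\noindent\underline{Density of $\cO'_{\varphi,m}$.}
The spectrum of $U$ is $\Sp^1$, so for each open arc $J$ the set $\{\psi\in\cS:\one_J(U)\psi\ne0\}$ is open and dense in $\cS$. Hence there is a unit vector $\psi\in\cS$, with $\|\psi-\varphi\|<1/m$, whose spectral measure has full support. By Theorem \ref{dms} there are arbitrarily small $\vartheta$ for which $\psi$ is orthogonal to all the eigenvectors of $Ue^{-\im\vartheta\la\cdot,\psi\ra\psi}$. The corresponding symbols are in $\cO'_{\varphi,m}$.

\smallskip
The intersection of all these sets is residual in $\cO$. For $v$ in it, $U$ has no eigenvalues and $\one_\cC(U)=1$. By \eqref{nosc} the spectrum is purely absolutely continuous. Proposition \ref{grow} with $\mathcal G=\cC$ and Lemma \ref{mono}(iii) give $\|\cU(t)u_0\|_s\asymp t^s$ for every nonzero $u_0\in\cH^s$. \qed

\appendix
\section{Proof of Lemma \ref{ex}}\label{s:app}

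Put $w_j:=x_j+\im\xi_j$ and $r:=|w_1|^2$ on $\Sp^3$. The function $r$ is invariant under the Reeb flow. So $dr$ vanishes on the contact plane only along the critical circles $\{w_1=0\}$ and $\{w_2=0\}$, where the transverse Hessian is definite. Thus $r$ is saddle free. For small $\eta>0$ and a large fixed $k$, we consider the functions $h$ with
\[
\|h-(1-\eta)r-\eta(x_1+x_2)\|_{C^k}<\eta^2 .
\]
They converge to $r$ in $C^k$ as $\eta\to0$, and so they are saddle free for small $\eta$.

\smallskip
\noindent\underline{Proof of (i) and (ii).}
Fibre a fixed thin tube around $\{w_1=0\}$ by the discs $\{\arg w_2=\varphi\}$. On each disc $h$ is strictly convex in $w_1$, with an interior minimum of value $m(\varphi)=\eta\cos\varphi+O(\eta^2)$. In the same way, near $\{w_2=0\}$ the fibrewise maximum is $M(\varphi)=1-\eta+\eta\cos\varphi+O(\eta^2)$. Let $[m_-,m_+]$ and $[M_-,M_+]$ be the ranges of $m$ and $M$. Up to $O(\eta^2)$,
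\[
m_-=-\eta,\qquad m_+=\eta,\qquad M_-=1-2\eta,\qquad M_+=1 .
\]
The range of $h$ is $[m_-,M_+]$. Its length exceeds $1$, which proves (i).

All critical values lie in $[m_-,m_+]\cup[M_-,M_+]$. So for $E\in(m_+,M_-)$ the level $\{h=E\}$ is diffeomorphic to $\{h=\frac12\}$, which is a single torus. For these $E$, the numbers $E\pm1$ are outside the range of $h$. For a regular value $E\in(m_-,m_+)$, the level fibres over the proper arcs forming $\{m\le E\}$, with circles that shrink to points at the ends. So it is a union of spheres. The same holds in $(M_-,M_+)$, and (ii) follows.

\smallskip
\noindent\underline{Proof of (iii).}
This is the measure estimate of Arnold and Herman \cite{Arnold,Herman77}, and we recall the argument. Fix $\delta,\gamma>0$ and let $E\in[\delta,1-\delta]$. On the torus $\{r=E\}$ the foliation is $E\,d\arg w_1+(1-E)\,d\arg w_2=0$. Its return map to $\{\arg w_2=0\}$ is the rotation by $\varrho(E):=1-1/E$, in units of $2\pi$. As $\eta\to0$, the return maps $f_E$ of $h$ converge to these rotations in $C^{k-2}$, jointly in $E$ and the angle. Let $\rho(E)$ be their rotation number, and put
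\[
D_\gamma:=\{\varrho\in\R:\ |q\varrho-p|\ge\gamma q^{-2}\ \ \forall p\in\Z,\ q\ge1\}.
\]
By the local linearization theorem \cite{Herman}, if $k$ is large and $\rho(E)\in D_\gamma$, then $f_E$ is conjugated to a rotation by a map which is $o(1)$-close to the identity in $C^1$, uniformly in $E$. Comparing $f_{E'}$ with $f_E$ in the linearizing coordinate gives
\[
|\rho(E')-\rho(E)|\le(1+o(1))\,|\varrho(E')-\varrho(E)|\qquad\text{whenever }\rho(E)\in D_\gamma .
\]
Also, $\rho$ is continuous and converges uniformly to $\varrho$. Therefore
\[
\big|\varrho(\rho^{-1}(D_\gamma))\big|\ge\big|D_\gamma\cap\varrho([\delta,1-\delta])\big|-o(1).
\]
Choosing first $\gamma$ and then $\eta$ small, we find that $e^{-2\pi\im E}\in\cK$ for all $E\in[\delta,1-\delta]$ outside a set of measure $\delta$. Finally, $r$ pushes $\vol$ to the uniform measure on $[0,1]$. So the density of $h_*\vol$ tends to $1$ uniformly on $[\delta,1-\delta]$, and (iii) follows by taking $\delta=\e/5$. \qed

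\end{document}
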